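\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\A{\mathcal{A}}
\def\Li{\mathrm{Li}}
\def\Cl{\mathrm{Cl}}
\def\pf{\par{\bf Proof: }}
\def\fin{\hfill$\Box$\par}

\begin{document}
\title{The Borel regulator has infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r\geq 2$ we prove that the values of the Borel regulator
$K_{2r-1}(\C)\to\R$ span an infinite-dimensional $\Q$-vector space.
This follows from a lower bound for the number of linearly independent
values of the real $r$-logarithm at roots of unity. In particular, the
values of the Lobachevsky function at rational multiples of $\pi$ span
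an infinite-dimensional $\Q$-vector space, as Milnor's conjecture
predicts. So do the volumes of the ideal hyperbolic tetrahedra with
rational dihedral angles.
\end{abstract}

\section{Polylogarithms at roots of unity}
\label{s1}

Let $r\geq 2$ be an integer. We denote by $\mu_N\subset\C$ the group of
$N$-th roots of unity, by $\varphi$ the Euler function, and by $\Li_r$
the principal branch of the polylogarithm $\sum_{k\geq1}x^k/k^r$. For
$|\zeta|=1$ we put
$$\Cl_r(\zeta)=\mathrm{Im}\,\Li_r(\zeta),\quad \epsilon=i\qquad
\text{if $r$ is even},$$
$$\Cl_r(\zeta)=\mathrm{Re}\,\Li_r(\zeta),\quad \epsilon=1\qquad
\text{if $r$ is odd}.$$
The other component of $\Li_r(\zeta)$ is the Fourier series of a
Bernoulli polynomial. So, for a root of unity $\zeta$,
\begin{equation}
\label{bern}
\Li_r(\zeta)\in\epsilon\,\Cl_r(\zeta)+(2\pi i)^r\Q .
\end{equation}
For a subfield $F\subset\C$ we denote by $V_F(N)\subset\C$ the
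$F$-vector space spanned by the numbers $\Cl_r(\zeta)$, $\zeta\in\mu_N$.

\begin{theor}
\label{main}
There is a constant $c(r)>0$ such that, for every $N\geq1$ and every
number field $F\subset\C$ containing $\mu_N$,
$$\dim_F V_F(N)\ \geq\ c(r)\sqrt{\frac{N}{[F:\Q]}}-2 .$$
\end{theor}

We can take $F=\Q(\mu_N)$, and we have
$\dim_\Q V_\Q(N)\geq\dim_FV_F(N)$. If $N$ is divisible by all the primes
$p\leq m$, then
\begin{equation}
\label{euler}
\frac{N}{\varphi(N)}\geq\prod_{p\leq m}\Bigl(1-\frac1p\Bigr)^{-1}\geq\log m .
\end{equation}
This gives

\begin{cor}
\label{cormain}
We have $\dim_\Q V_\Q(N)\geq c(r)\sqrt{N/\varphi(N)}-2$. For each fixed
$r\geq2$, the values of $\Cl_r$ at the roots of unity span an
infinite-dimensional $\Q$-vector space.
\end{cor}

For $r=2$, Milnor's conjecture ([M1], see also [M2]) predicts
$\dim_\Q V_\Q(N)=\varphi(N)/2$ for $N\geq3$. As far as we know, there was
no $r\geq2$ for which two of the numbers $\Cl_r(\zeta)$ were known to be
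linearly independent over $\Q$. The theorems of Ball--Rivoal ([BR]) and
Fischler ([F]) let the weight tend to infinity. Those of
David--Hirata-Kohno--Kawashima ([DHK]) concern arguments close to $0$.
Calegari--Dimitrov--Tang ([CDT]) proved that the single value
$L(2,\chi_{-3})$ is linearly independent of $1$ and $\pi^2$.

The closest result in fixed weight is due to Lai--Li ([LL]). They proved
that the combinations $\zeta(r,a/N)-(-1)^r\zeta(r,1-a/N)$ of Hurwitz zeta
values span over $\Q$ a space of dimension $\gg\log N$. These numbers are
the finite Fourier transforms of ours. If $V_\Q(N)$ had dimension one,
they would lie in a line over $\Q(\mu_N)$, and a lower bound of this size
over $\Q$ does not exclude that. This is why we prove independence over
the cyclotomic field itself.

Sections \ref{s2}--\ref{s5} contain the proof of Theorem \ref{main}. Its
frame is Siegel's method ([S]). Fischler ([F]) showed that an auxiliary
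function given by the box principle can replace a logarithmic bound by a
square root for values of polylogarithms, and we follow this idea. Moduli
with many small prime factors were used in a different way in [FSZ]. Two
points are specific to our construction. The linear forms are integrals
over paths of length $O(1/N)$ joining consecutive roots of unity, so
that the gain at one archimedean place outweighs the degree $\varphi(N)$.
Also, the integrands form a module over a ring of polynomials and
produce no polylogarithm of weight less than $r$.

\section{A local formula}
\label{s2}

In sections \ref{s2}--\ref{s5} we fix an integer $M$, larger than a
constant $M_0(r)>r$, and a number field $F\subset\C$ of degree $d$
containing $\mu_{2M}$. For $\lambda\in F$ we denote by $\|\lambda\|$ the
largest absolute value of a conjugate of $\lambda$. An integer $n$ will
tend to infinity, and it is always assumed large in terms of $r,M,F$. The
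letter $C$ denotes positive constants which may depend on $r,M,F$ but not
on $n$. The constants implied by $O(n)$ depend only on $r$.

We put
$$\eta=e^{2\pi i/M},\qquad z=x^M,\qquad \theta=x\frac{d}{dx},\qquad
\A=F\Bigl[x,\frac1{1+z}\Bigr],$$
$$f_a=\frac{x^a}{1+z}\quad(0\leq a<M),\qquad
\Delta f=\sum_{j=0}^r(-1)^{r-j}\binom rj f(\eta^j)\quad(f\in\A).$$
Since $z=1$ at the points $\eta^j$, the number $\Delta f$ is defined and
belongs to $F$.

Let $S$ be the complement in $\C$ of the half-lines
$(2j+1)\pi i/M+\R_{\geq0}$, $j\in\Z$. It is simply connected. For
$h\in\A$ we choose a holomorphic function $H$ on $S$ with
$H^{(r)}(u)=h(e^u)$, and we define
$$J(h)=\sum_{j=0}^r(-1)^{r-j}\binom rj H(2\pi ij/M).$$
An $r$-th difference kills the polynomials of degree less than $r$, so
$J(h)$ does not depend on the choice of $H$. The map $J:\A\to\C$ is
$F$-linear and satisfies
\begin{equation}
\label{exact}
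J(\theta^rf)=\Delta f .
\end{equation}
We put $\xi_a=J(f_a)$.

For a vector $g=(g_0,\dots,g_{r-1})\in\A^r$ we define
$$\nabla g=(\theta g_m+m\,g_{m-1})_{0\leq m<r},\qquad
I(g)=J\Bigl(\sum_{m=0}^{r-1}\frac{(-\theta)^m g_m}{m!}\Bigr).$$
We have $\nabla(Ag)=(\theta A)g+A\nabla g$ for $A\in\A$. Finally, let
$\kappa=2\pi r+2$ and
$$U=\{u\in\C:\ |u|\leq\kappa/M,\ |1+e^{Mu}|\geq1/4\}.$$
For $h\in\A$ we put $|h|_U=\sup_{u\in U}|h(e^u)|$, and for $g\in\A^r$ we
put $|g|_U=\max_m|g_m|_U$.

\begin{lemma}
\label{local}
For $g\in\A^r$ and $0\leq a<M$:

a) $I(\nabla g)=\dfrac{(-1)^{r-1}}{(r-1)!}\,\Delta g_{r-1}$;

b) $|I(g)|\leq C\,|g|_U$;

c) $\xi_a\in(2\pi i)^rF+\epsilon\,V_F(2M)$.
\end{lemma}

\pf a) The sum $\sum_m(-\theta)^m(\theta g_m+mg_{m-1})/m!$ telescopes to
$(-1)^{r-1}\theta^rg_{r-1}/(r-1)!$, and we apply (\ref{exact}).

b) We can take
$$H(u)=\int_{-1/M}^u\frac{(u-w)^{r-1}}{(r-1)!}\,h(e^w)\,dw .$$
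To reach $2\pi ij/M$ we integrate along a vertical segment and then
along a horizontal one. These paths lie in $S$. On them we have
$|w|\leq(2\pi r+1)/M$ and $|1+e^{Mw}|\geq1-1/e$, so they form a compact
subset of the interior of $U$. In the variable $w$ the operator $\theta$
is $d/dw$. Cauchy's inequalities therefore bound $\theta^mg_m$ on the
paths by $C|g|_U$.

c) The partial fraction expansion of $f_a$ is
$$f_a=\frac1M\sum_{\alpha^M=-1}\frac{\alpha^a}{1-x/\alpha}.$$
For $h=1/(1-x/\alpha)$ we can take $H(u)=u^r/r!+\Li_r(e^u/\alpha)$. Since
$\alpha$ and $\eta^j/\alpha$ belong to $\mu_{2M}$, the assertion follows
from (\ref{bern}).\fin

\section{The definition of the linear forms}
\label{s3}

We associate to a polynomial $p\in\Q[s]$ the vector
$$v(p)=\bigl(p(\theta)f_0,\ p'(\theta)f_0,\ \dots,\
p^{(r-1)}(\theta)f_0\bigr)\in\A^r .$$
The Leibniz rule gives $\nabla v(p)=v(sp)$. We put
$$\Pi(s)=\Bigl(\frac{M^{3n}}{(3n)!}\prod_{j=1}^{3n}(s+jM)\Bigr)^r,\qquad
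p_k=s^k\,\Pi,\qquad v_k=v(p_k)\qquad(0\leq k\leq r).$$
The polynomials $p_k$ have degree at most $L=r(3n+1)$. They take integer
values on $\Z$. Indeed, the part of $(3n)!$ prime to $M$ divides any
product of $3n$ consecutive terms of an integer progression with
difference $M$, and the remaining part divides $M^{3n}$. We put
$$\ell=\mathrm{lcm}(1,\dots,L),\qquad\delta=2^{L+1}\ell^{\,r}.$$
By Chebyshev's estimate, $\delta=e^{O(n)}$.

\begin{prop}
\label{forms}
Let $0\leq k\leq r$ and $0\leq t\leq3Mn$, and let $a$ be the remainder of
$t$ modulo $M$. Then
$$\delta\,I(x^tv_k)=\lambda+\lambda'\xi_a$$
with $\lambda,\lambda'\in\OO_F$. Moreover, $\|\lambda\|$, $\|\lambda'\|$
and $\delta\,|x^tv_k|_U$ are at most $M^{7rn}$.
\end{prop}

\pf We write $t=a+bM$, so that $b\leq3n$, and we put $q(s)=p_k(s-t)$.
Since $x^t\theta=(\theta-t)x^t$ as operators, the $m$-th component of
$x^tv_k$ is $q^{(m)}(\theta)(x^tf_0)$. We have
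$$x^tf_0=(-1)^bf_a+\sum_{j=1}^b(-1)^{j-1}x^{t-jM}.$$
The polynomial $q$ vanishes to order at least $r$ at $t-jM$ for
$1\leq j\leq 3n$. Thus, for $m<r$, the operator $q^{(m)}(\theta)$ kills
all the monomials in this sum. We obtain
$$I(x^tv_k)=(-1)^bJ\bigl(T(\theta)f_a\bigr),\qquad
T(s)=\sum_{m=0}^{r-1}\frac{(-s)^m}{m!}\,q^{(m)}(s).$$

For a polynomial $P$ we put $(D_sP)(y)=(P(y)-P(s))/(y-s)$. Taylor's
formula for $q$ at the point $s$, evaluated at $0$, reads
$$T(s)=q(0)+s^rq^\flat(s),\qquad q^\flat(s)=(-1)^{r-1}(D_s^rq)(0).$$
Here $q^\flat\in\Q[s]$ has degree at most $L$. The absence from $T$ of
the terms $s,\dots,s^{r-1}$ is the reason why the lower weights do not
appear. By (\ref{exact}),
\begin{equation}
\label{lf}
I(x^tv_k)=(-1)^b\Bigl(q(0)\,\xi_a+\Delta\bigl(q^\flat(\theta)f_a\bigr)\Bigr).
\end{equation}

For any polynomial $P$ of degree at most $L$ we have
\begin{equation}
\label{newton}
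P(\theta)f_a=x^a\sum_{j=0}^L\frac{P_j\,(-z)^j}{(1+z)^{j+1}},\qquad
P_j=\sum_{l=0}^j(-1)^{j-l}\binom jlP(a+lM).
\end{equation}
To see this, expand $f_a=x^a\sum_{l\geq0}(-z)^l$ and use
$P(a+lM)=\sum_jP_j\binom lj$. We take $P=q^\flat$ and $x=\eta^j$, and we
get
\begin{equation}
\label{rat}
\Delta\bigl(q^\flat(\theta)f_a\bigr)
=(\eta^a-1)^r\sum_{j=0}^L\frac{(-1)^jq^\flat_j}{2^{j+1}} .
\end{equation}

We now control the denominators. Let $s\in\Z$, and let $P$ be an
integer-valued polynomial of degree at most $L$. Then $P(y)$ is a
$\Z$-linear combination of the $\binom{y-s}{j}$ with $j\leq L$. For
$j\geq1$ we have
$$\frac1{y-s}\binom{y-s}j=\frac1j\binom{y-s-1}{j-1},$$
so $\ell\,D_sP$ is again integer-valued. Applying this $r$ times to $q$,
we see that $\ell^{\,r}q^\flat(s)\in\Z$. Formulas (\ref{lf}) and
(\ref{rat}) now give $\lambda,\lambda'\in\OO_F$.

It remains to estimate the sizes. For complex $s$ with $|s|\leq M(L+2)$
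we have
$$|\Pi(s)|\leq\Bigl(M^{6n}\frac{(2L+2)^{3n}}{(3n)!}\Bigr)^r
\leq M^{6rn}e^{r(2L+2)},$$
and $|s|^k\leq e^n$ because $n$ is large. By Cauchy's inequalities,
\begin{equation}
\label{size}
|p_k^{(m)}(s)|\leq M^{6rn}e^{O(n)}\qquad
\text{for } 0\leq m\leq r,\ |s|\leq M(L+1).
\end{equation}
This bounds $q(0)=p_k(-t)$. It also bounds $q^\flat(s)$ for
$0\leq s\leq M(L+1)$, since $q^\flat(s)=\pm q^{(r)}(\sigma)/r!$ for some
$\sigma\in[0,s]$. Hence $\|\lambda\|$ and $\|\lambda'\|$ are at most
$M^{6rn}e^{O(n)}$.

For $x=e^u$ with $u\in U$ we have $|x^t|\leq e^{3\kappa n}$,
$|z|\leq e^\kappa$ and $|1+z|\geq1/4$. We apply (\ref{newton}) to $f_0$
and $P=p_k^{(m)}$, and we use (\ref{size}). This gives
$\delta|x^tv_k|_U\leq M^{6rn}e^{O(n)}$. The implied constants depend only
on $r$, so all these factors $e^{O(n)}$ are at most $M^{rn}$ if $M_0(r)$
is large enough.\fin

\section{Non-vanishing}
\label{s4}

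We will multiply the vectors $v_k$ by a polynomial $R$ about whose zeros
we have no information. The next statement holds for any such $R$.

\begin{prop}
\label{zero}
Let $R\in F[x]$ be non-zero, of degree at most $Mn$. Then $1$ is an
$F$-linear combination of the numbers
$$I(Rx^tv_k),\qquad 0\leq k\leq r,\quad 0\leq t\leq3Mn-\deg R .$$
\end{prop}

\pf We first find a relation between $v_0,\dots,v_r$. Let
$\gamma=(3n+1)M$ and $p(s)=(s+\gamma)^r\Pi(s)$. Then $p(s-M)=p_r(s)$, and
$p_r$ vanishes to order $r$ at $0$. So, for $m<r$,
$$z\,p^{(m)}(\theta)f_0=p_r^{(m)}(\theta)(zf_0)
=p_r^{(m)}(\theta)(1-f_0)=-p_r^{(m)}(\theta)f_0 .$$
This says that $z\,v(p)+v_r=0$, that is,
\begin{equation}
\label{rel}
(1+z)\,v_r+z\sum_{k=0}^{r-1}\binom rk\gamma^{r-k}v_k=0 .
\end{equation}

Let $W=\det(v_0,\dots,v_{r-1})$. We have $\nabla v_k=v_{k+1}$, and
$\nabla-\theta$ is a matrix of trace zero. Therefore
$$\theta W=\det(v_0,\dots,v_{r-2},v_r)=-\frac{r\gamma z}{1+z}\,W,$$
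and $W=W(0)(1+z)^{-r(3n+1)}$. The value $W(0)$ is the determinant of the
matrix $(p_k^{(m)}(0))_{0\leq k,m<r}$. This matrix is triangular, with
non-zero diagonal entries $k!\,\Pi(0)$. So $W(1)\neq0$. Let $\OO_1$ be
the local ring of $F[x]$ at $x=1$. We have shown that
$v_0,\dots,v_{r-1}$ is a basis of $\OO_1^r$. The congruences between
vectors below are taken in this module.

We write $R=(x-1)^\nu R_1$ with $R_1(1)\neq0$, and we put
$$Q=R_1^2\prod_{j=1}^r(x-\eta^j).$$
Since $M>r$, we have $Q(1)\neq0$. Hence there are polynomials
$A_0,\dots,A_{r-1}\in F[x]$ of degree at most $\nu$ such that
$$G:=Q\sum_{k=0}^{r-1}A_kv_k\equiv(0,\dots,0,1)\pmod{(x-1)^{\nu+1}} .$$
The last component of $G$ takes the value $1$ at $x=1$ and vanishes at
$\eta,\dots,\eta^r$. By Lemma \ref{local} a),
\begin{equation}
\label{one}
I(\nabla G)=-\frac1{(r-1)!}.
\end{equation}
Since $\nabla(0,\dots,0,1)=0$, we also have
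\begin{equation}
\label{cong}
\nabla G\equiv0\pmod{(x-1)^\nu}.
\end{equation}

With the convention $A_{-1}=A_r=0$, we have
$$\nabla G=\sum_{k=0}^rB_kv_k,\qquad B_k=\theta(QA_k)+QA_{k-1}.$$
The polynomials $B_k$ are divisible by $R_1$ and have degree at most
$2Mn+r\leq3Mn$. Since $(1+z)R_1$ does not vanish at $1$, there is a
multiple $E$ of $R_1$, of degree at most $Mn$, with
$(1+z)E\equiv B_r\pmod{(x-1)^\nu}$. We subtract $E$ times the relation
(\ref{rel}) and obtain
$$\nabla G=\sum_{k=0}^rB'_kv_k .$$
The polynomials $B'_k$ are still divisible by $R_1$ and of degree at most
$3Mn$, and now $B'_r$ is divisible by $(x-1)^\nu$. Since
$v_0,\dots,v_{r-1}$ is a basis of $\OO_1^r$, the congruence (\ref{cong})
shows that the other $B'_k$ are also divisible by $(x-1)^\nu$. So $R$
divides every $B'_k$, and the proposition follows from (\ref{one}).\fin

\section{The auxiliary polynomial and the lower bound}
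\label{s5}

Let $\omega$ be the least integer $\geq\sqrt{dM}$. We have
$M\leq\omega^2\leq4dM$.

\begin{prop}
\label{aux}
There is a non-zero polynomial $R\in\OO_F[x]$, of degree less than $Mn$,
whose coefficients $\lambda$ satisfy $\|\lambda\|\leq M^{5n}$, and such
that
$$|R|_U\leq M^{5n-\omega n/3}.$$
\end{prop}

\pf We fix a $\Z$-basis of $\OO_F$ and put $\Omega=\omega n$. Let $P$ be
a polynomial of degree less than $Mn$ whose coefficients have coordinates
of absolute value less than $M^{4n}$ in this basis. We write
$$P(1+2\kappa y/M)=\sum_{j\geq0}c_j(P)\,y^j .$$
For $u\in U$ we have $|e^u-1|\leq2\kappa/M$, so
$|P|_U\leq\sum_j|c_j(P)|$. The inequality $\binom lj\leq(Mn)^j/j!$ for
$l<Mn$ gives
$$|c_j(P)|\leq Y\frac{(2\kappa n)^j}{j!}\leq Ye^{2\kappa n},\qquad
Y=CnM^{4n}.$$
For $0\leq y\leq\Omega$ we have
$\sum_{j\geq\Omega}y^j/j!\leq(ey/\Omega)^\Omega$. Since
$\omega\geq\sqrt M$ and $M$ is large, we deduce
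\begin{equation}
\label{tail}
\sum_{j\geq\Omega}|c_j(P)|\leq Y(2e\kappa/\omega)^\Omega\leq YM^{-\Omega/3}.
\end{equation}

The disc of radius $Ye^{2\kappa n}$ can be covered by at most
$(3e^{2\kappa n}M^{\Omega/3})^2$ squares of side $YM^{-\Omega/3}$. This
number is less than $M^\Omega$, because $M$ is large and $\Omega\geq n$.
So the point $(c_0(P),\dots,c_{\Omega-1}(P))\in\C^\Omega$ lies in one of
fewer than $M^{\Omega^2}$ boxes.

There are $M^{4dMn^2}\geq M^{\Omega^2}$ polynomials $P$ with all
coordinates in $\{0,\dots,M^{4n}-1\}$. Two of them fall in the same box.
Let $R$ be their difference. It satisfies (\ref{tail}), and
$|c_j(R)|\leq2YM^{-\Omega/3}$ for $j<\Omega$. Hence
$$|R|_U\leq(2\Omega+1)YM^{-\Omega/3}\leq M^{5n-\omega n/3}$$
for $n$ large. Its coefficients satisfy
$\|\lambda\|\leq CM^{4n}\leq M^{5n}$.\fin

We denote by $D$ the dimension of the $F$-vector space
$$\mathcal V=F+F\xi_0+\dots+F\xi_{M-1}\subset\C .$$
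It does not depend on $n$. The following lemma is a form of Siegel's
criterion.

\begin{lemma}
\label{siegel}
Let $B\geq1$ and $\rho>0$. Consider a family of linear combinations of
$1,\xi_0,\dots,\xi_{M-1}$ whose coefficients $\lambda\in\OO_F$ satisfy
$\|\lambda\|\leq B$. Suppose that these numbers have absolute value at
most $\rho B$, and that their $F$-span contains $1$. Then
$1\leq C\rho B^{Dd}$, where $C$ depends only on $r,M,F$.
\end{lemma}

\pf We fix an $F$-basis of $\mathcal V$ in which
$1,\xi_0,\dots,\xi_{M-1}$ have coordinates in $\OO_F$. The members of the
family then have coordinates in $\OO_F$, with all conjugates bounded by
$CB$. We choose members $y_1,\dots,y_m$ which form a basis of the
$F$-span of the family. We have $m\leq D$ and $1=\sum_jb_jy_j$ with
$b_j\in F$.

The matrix of the coordinates of $y_1,\dots,y_m$ has a non-zero minor
$\beta\in\OO_F$ of order $m$. We have $\|\beta\|\leq CB^m$, and the norm
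of $\beta$ is a non-zero integer. So $|\beta|^{-1}\leq CB^{m(d-1)}$.
Cramer's rule gives $|b_j|\leq CB^{m-1}|\beta|^{-1}\leq CB^{md-1}$.
Therefore $1\leq\sum_j|b_jy_j|\leq C\rho B^{Dd}$.\fin

{\bf Proof of Theorem \ref{main}: }We take the polynomial $R$ of
Proposition \ref{aux} and consider the numbers
$$y_{t,k}=\delta\,I(Rx^tv_k),\qquad
0\leq k\leq r,\quad0\leq t\leq3Mn-\deg R .$$
Let $B=M^{(7r+6)n}$. By Proposition \ref{forms}, each $y_{t,k}$ is a
linear combination of $1,\xi_0,\dots,\xi_{M-1}$ whose coefficients
$\lambda\in\OO_F$ satisfy
$$\|\lambda\|\leq Mn\cdot M^{5n}\cdot M^{7rn}\leq B .$$
By Lemma \ref{local} b) and Propositions \ref{forms} and \ref{aux},
$$|y_{t,k}|\leq C\,|R|_U\cdot\delta|x^tv_k|_U\leq M^{-\omega n/3}B .$$
By Proposition \ref{zero}, the $F$-span of the $y_{t,k}$ contains $1$.
Lemma \ref{siegel} gives
$$1\leq C\,M^{(7r+6)Ddn-\omega n/3}.$$
We let $n$ tend to infinity and obtain
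$$D\geq\frac{\omega}{3(7r+6)d}\geq\frac1{30r}\sqrt{\frac Md}.$$
By Lemma \ref{local} c), we have $D\leq2+\dim_FV_F(2M)$. This proves the
theorem for $N=2M$ with $M>M_0(r)$. For the remaining even $N$ it holds
once $c(r)\sqrt{2M_0(r)}\leq2$.

If $N$ is odd, then $F$ contains $\mu_{2N}$. The identity
$\Li_r(-\zeta)=2^{1-r}\Li_r(\zeta^2)-\Li_r(\zeta)$ shows that
$V_F(2N)=V_F(N)$, so this case follows from the even one.\fin

\section{The rank of the Borel and Beilinson regulators}
\label{s6}

We put $\R(r)=(2\pi i)^r\R$. The Beilinson regulator is a morphism
\begin{equation}
\label{reg}
K_{2r-1}(\C)\to H^1_{\mathcal D}(\C,\R(r))=\C/\R(r)\simeq\R(r-1).
\end{equation}
The normalized Borel regulator is twice this morphism ([Bu]). Dan ([D])
describes (\ref{reg}) by an explicit cocycle on $GL(\C)$, obtained by
repeated transgression of the Chern character. He also points out what
could be deduced from a regulator of this kind which is injective.

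For a number field, Borel ([Bo]) proved that the regulators attached to
all the complex embeddings, taken together, are injective modulo torsion.
For a single embedding, Ramakrishnan ([R]) conjectured that the regulator
with values in $\C/(2\pi i)^r\Q$ is injective on
$K_{2r-1}(\overline\Q)\otimes\Q$. We refer to [N] and [CZ] for the role
of this conjecture in Hilbert's third problem. Borel's theorem by itself
does not prevent the image of (\ref{reg}) from having rank one.

\begin{theor}
\label{regul}
Let $r\geq2$. The image of $K_{2r-1}(\Q(\mu_N))$ under the morphism
$(\ref{reg})$ has rank at least $c(r)\sqrt{N/\varphi(N)}-2$. In
particular, the images of $K_{2r-1}(\C)$ under the Borel and Beilinson
regulators have infinite rank.
\end{theor}

\pf Beilinson ([Be], see also [Ne]) constructed, for every root of unity
$\zeta\neq1$, an element of $K_{2r-1}(\Q(\zeta))\otimes\Q$ whose
regulator is the class of $\Li_r(\zeta)$ in $\C/\R(r)$. By (\ref{bern}),
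this class corresponds to $\epsilon\,\Cl_r(\zeta)\in\R(r-1)$. For $N>1$,
the relation $\sum_{\zeta\in\mu_N}\Li_r(\zeta)=N^{1-r}\Li_r(1)$ shows
that $V_\Q(N)$ is spanned by the values at $\zeta\neq1$. So the
$\Q$-span of the image contains $\epsilon V_\Q(N)$, and we apply
Corollary \ref{cormain}. For $N=1$ the bound is not positive.\fin

\section{Hyperbolic volumes and Dirichlet $L$-values}
\label{s7}

The function $\Cl_2$ is the restriction of the Bloch--Wigner dilogarithm
to the unit circle. The Lobachevsky function is
$$\Lambda(t)=-\int_0^t\log|2\sin y|\,dy=\tfrac12\Cl_2(e^{2it}).$$

\begin{theor}
\label{vol}
Each of the following sets of real numbers spans an infinite-dimensional
$\Q$-vector space:

a) the values $\Lambda(t)$, $t\in\pi\Q$;

b) the volumes of the ideal hyperbolic tetrahedra whose dihedral angles
belong to $\pi\Q$;

c) the volumes of the representations $\pi_1(X)\to SL_2(\C)$, where $X$
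runs over the closed connected oriented $3$-manifolds.
\end{theor}

\pf Part a) is Corollary \ref{cormain} for $r=2$.

The volume of an ideal tetrahedron is the sum of the values of $\Lambda$
at the three dihedral angles at a vertex ([M1]). For the angles
$2t,\ \pi/2-t,\ \pi/2-t$, with $0<t<\pi/2$, this sum is $2\Lambda(t)$.
Since $\Lambda$ is odd and has period $\pi$, part b) follows from a).

We regard $SL_2(\C)$ as a discrete group. By the theorem of Bloch--Wigner
([DS], [Du]), $H_3(SL_2(\C),\Q)$ maps onto the Bloch group of $\C$
tensored with $\Q$, and the volume class corresponds to the Bloch--Wigner
dilogarithm. For a root of unity $\zeta\neq1$, the symbol $[\zeta]$
belongs to this group, because $\zeta\wedge(1-\zeta)$ is torsion. Every
integral homology class of degree $3$ is represented by a closed oriented
$3$-manifold, possibly disconnected. So the span in c) contains the span
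in a).\fin

The values $L(r,\chi)$ with $\chi(-1)=(-1)^r$ are cyclotomic multiples of
$\pi^r$. For the other parity we obtain

\begin{theor}
\label{lval}
Let $r\geq2$, $m\geq2$ and $F=\Q(\mu_{m!})$. Let $\chi$ run over the
primitive Dirichlet characters with $\chi(-1)=(-1)^{r-1}$ and conductor
dividing $m!$. The numbers $L(r,\chi)$ span an $F$-vector space of
dimension at least $c(r)\sqrt{\log m}-2$.
\end{theor}

\pf Let $N=m!$. The exponent of $(\Z/N\Z)^*$ divides $N$, so $F$ contains
the values of all the characters modulo a divisor of $N$. For
$\zeta\in\mu_N$ we have
$$2\epsilon\,\Cl_r(\zeta)=\sum_{k\geq1}\frac{\psi(k)}{k^r},\qquad
\psi(k)=\zeta^k+(-1)^{r-1}\zeta^{-k}.$$
We group the terms according to $b=\gcd(k,N)$. The function
$k'\mapsto\psi(bk')$ on $(\Z/(N/b)\Z)^*$ has parity $(-1)^{r-1}$, so it
is an $F$-linear combination of characters of this parity. The $L$-value
at $r$ of such a character differs from that of the associated primitive
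character by Euler factors which belong to $F$. Hence the space in the
statement contains $\epsilon V_F(N)$. We conclude by Theorem \ref{main}
and (\ref{euler}).\fin

\section{A remark concerning the questions of Milnor and Thurston}
\label{s8}

The lower bound of Corollary \ref{cormain} is at best of order
$\sqrt{\log\log N}$, far from the expected $\varphi(N)/2$. It gives
nothing for prime $N$, and it does not name two values whose ratio is
irrational. Milnor's conjecture and the injectivity of the regulator are
therefore not proved here.

Thurston ([T], Question 23) asked for a proof that the volumes of
hyperbolic $3$-manifolds are not all rationally related. Theorem
\ref{vol} settles the corresponding questions for ideal tetrahedra with
rational angles and for representations. It does not settle the question
for complete hyperbolic manifolds, because we do not know whether the
numbers $\Lambda(t)$, $t\in\pi\Q$, all lie in the $\Q$-span of their
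volumes. By Theorem \ref{vol}, this geometric statement would imply that
the span of the volumes has infinite dimension.

\vskip 4mm
{\bf References:}

[BR]: K. Ball, T. Rivoal: Irrationalit\'e d'une infinit\'e de valeurs de
la fonction z\^eta aux entiers impairs, Invent. Math. 146(2001),
p. 193-207

[Be]: A. Beilinson: Higher regulators and values of $L$-functions,
J. Soviet Math. 30(1985), p. 2036-2070

[Bo]: A. Borel: Cohomologie de $SL_n$ et valeurs de fonctions z\^eta aux
points entiers, Ann. Scuola Norm. Sup. Pisa 4(1977), p. 613-636

[Bu]: J.I. Burgos Gil: The Regulators of Beilinson and Borel, CRM
Monograph Series 15, AMS

[CDT]: F. Calegari, V. Dimitrov, Y. Tang: The linear independence of $1$,
$\zeta(2)$, and $L(2,\chi_{-3})$, arXiv:2408.15403

[CZ]: J. Campbell, I. Zakharevich: Hilbert's third problem and a
conjecture of Goncharov, arXiv:1910.07112

[D]: N. Dan: Multitransgression and regulators, arXiv preprint (2008)

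[DHK]: S. David, N. Hirata-Kohno, M. Kawashima: Can polylogarithms at
algebraic points be linearly independent?, Mosc. J. Comb. Number Theory
9(2020), p. 389-406

[Du]: J.L. Dupont: The dilogarithm as a characteristic class for flat
bundles, J. Pure Appl. Algebra 44(1987), p. 137-164

[DS]: J.L. Dupont, C.-H. Sah: Scissors congruences II, J. Pure Appl.
Algebra 25(1982), p. 159-195

[F]: S. Fischler: Linear independence of odd zeta values using Siegel's
lemma, arXiv:2109.10136

[FSZ]: S. Fischler, J. Sprang, W. Zudilin: Many odd zeta values are
irrational, Compos. Math. 155(2019), p. 938-952

[LL]: L. Lai, J. Li: A partial result towards the Chowla--Milnor
conjecture, arXiv preprint (2025)

[M1]: J. Milnor: Hyperbolic geometry: the first 150 years, Bull. Amer.
Math. Soc. 6(1982), p. 9-24

[M2]: J. Milnor: On polylogarithms, Hurwitz zeta functions, and the
Kubert identities, Enseign. Math. 29(1983), p. 281-322

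[Ne]: J. Neukirch: The Beilinson conjecture for algebraic number fields,
in: Beilinson's Conjectures on Special Values of $L$-Functions, Perspect.
Math. 4, Academic Press (1988), p. 193-247

[N]: W.D. Neumann: Hilbert's 3rd problem and invariants of 3-manifolds,
Geom. Topol. Monogr. 1(1998), p. 383-411

[R]: D. Ramakrishnan: Regulators, algebraic cycles, and values of
$L$-functions, Contemp. Math. 83(1989), p. 183-310

[S]: C.L. Siegel: \"Uber einige Anwendungen diophantischer
Approximationen, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no. 1

[T]: W.P. Thurston: Three dimensional manifolds, Kleinian groups and
hyperbolic geometry, Bull. Amer. Math. Soc. 6(1982), p. 357-381

\end{document}
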